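\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Fourier Transforms on General Linear Groups]{Fourier Transforms on the Finite General Linear Groups in $O(|G|\log|G|)$ Operations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Fourier transform on $G=GL_n(\F_q)$ or $G=SL_n(\F_q)$ can be computed in $O(|G|\log|G|)$ arithmetic operations, with an implied constant independent of both $n$ and $q$. The bound of Maslen, Rockmore and Wolff for $GL_n(\F_q)$ has order $4^nq^n|G|$. Our algorithm is exact, uses no fast matrix multiplication, and multiplies only by constants of modulus at most $2$. Among algorithms with constants so bounded it is optimal up to a constant factor. The main step is a fast diagonalization of the Gel'fand--Graev Hecke algebra.
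\end{abstract}

\maketitle

\section{Introduction}

The fast Fourier transform of Cooley and Tukey \cite{CT}, with its later extensions, computes the Fourier coefficients of a function on a cyclic group of order $N$ in $O(N\log N)$ operations. On an arbitrary finite group $G$ the characters are replaced by a complete set of inequivalent irreducible matrix representations. The number of arithmetic operations required, minimized over the choice of that set, is the \emph{complexity} $C(G)$. A basic problem is to decide which groups satisfy $C(G)=O(|G|\log|G|)$.

This is the natural target because of a matching lower bound. Let $L_2(G)\ge C(G)$ be the least number of steps when only additions, subtractions and multiplications by constants of modulus at most $2$ are allowed. Baum and Clausen \cite{BC} proved that every finite group satisfies
\begin{equation}\label{lower}
L_2(G)\ge\tfrac14|G|\log|G|.
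\end{equation}
The order $|G|\log|G|$ is attained by abelian groups \cite{BCT} and supersolvable groups \cite{Baum}, and the symmetric groups come within a logarithmic factor of it \cite{Maslen}.

The linear groups have been harder. Lafferty and Rockmore \cite{LR} treated $SL_2(\F_q)$ in $O(q^4\log q)$ operations. Refining the separation of variables method of \cite{MR}, Maslen, Rockmore and Wolff \cite[Theorem 1.3]{MRW} obtained
\[
C(GL_n(\F_q))\le\frac{4^nq^{n+1}-q}{4q-1}\,|GL_n(\F_q)|.
\]
Hsu and Umans \cite{HU} then gave the bound $O(|G|^{\omega/2+\epsilon})$ for linear groups, where $\omega$ is the exponent of matrix multiplication, and Umans \cite{Umans} extended it to all finite groups. With $\omega\le 9/4$ \cite{OAIomega} this is $O(|G|^{9/8+\epsilon})$. Very recently $O(|G|\log|G|)$ was reached for solvable groups and for $SL_2(\F_q)$ \cite{SL2}. For $n\ge3$, the earlier bounds known to us exceed $|G|$ by a power of $q$.

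We reach the target for every rank and every field.

\begin{theorem}\label{GL}
There is an absolute constant $c$ such that $G=GL_n(\F_q)$ satisfies
\[
C(G)\le L_2(G)\le c\,|G|\log|G|
\]
for all $n\ge1$ and all prime powers $q$.
\end{theorem}

\begin{theorem}\label{SL}
The same bound holds for $G=SL_n(\F_q)$.
\end{theorem}

Thus the cost per group element in \cite{MRW} falls from order $4^nq^n$ to $O(n^2\log q)$. By \eqref{lower}, $L_2(G)=\Theta(|G|\log|G|)$ for both families.

With unrestricted constants, cyclic groups are now known to have complexity $O(N(\log N)^{1-\delta})$ for $\delta=10^{-13}$ \cite{OAIdft}; see \cite{YL} for a larger $\delta$. Our algorithm inherits such a saving in large characteristic.

\begin{theorem}\label{unres}
Let $\delta\in(0,1)$ be any such exponent and let $\F_q$ have characteristic $p$. For $G=GL_n(\F_q)$ or $SL_n(\F_q)$, we have $C(G)=O\big(|G|\log|G|/(\log p)^{\delta}\big)$.
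\end{theorem}

The proof draws on several earlier ideas. We decompose along the mirabolic subgroup, following Bernstein and Zelevinsky \cite{BZ,Zel}. Double cosets were used for fast transforms in \cite{MRdouble}, and for a quantum Fourier transform on $GL_2(\F_q)$ in \cite{Bru}. The inverse transform on a shared subgroup in Lemma \ref{tensor} is adapted from \cite{Umans}. Our passage from the Hecke algebra to class functions is modelled on the Fourier--Whittaker expansion \cite{Sha} and on Laumon's geometric form of it \cite{Lau}. The principal new point is that this passage involves only $O(q^n)$ coordinates at each of its $n-1$ stages, and that each stage costs $O(n\log q)$ per coordinate.

Section \ref{background} collects the background. Section \ref{approach} describes the algorithm and states two results on which it rests. Section \ref{complexity} deduces Theorems \ref{GL}--\ref{unres}. The two results are proved in Sections \ref{corners} and \ref{bessel}, and two appendices contain auxiliary operation counts.

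\section{Background}\label{background}

\subsection{Fourier transforms and their cost}
We identify $f\in\C[G]$ with its coefficient function and declare the group elements orthonormal. Let $\hat G$ be a complete set of inequivalent irreducible matrix representations. Write $V_\pi$ and $d_\pi$ for the space and the degree of $\pi\in\hat G$. The \textbf{Fourier transform} sends $f$ to the matrices $\pi(f)=\sum_gf(g)\pi(g)$.

As in the work cited above, an algorithm is a straight-line program, so its constants and its indexing are precomputed. The \textbf{cost} of a linear map is the least number of additions, subtractions and multiplications by constants of modulus at most $2$ that compute it. Logarithms have base $2$ and implied constants are absolute. We use three facts.

\begin{itemize}
\item[(P1)] The unitary Fourier transform of an abelian group $A$, and its inverse, cost $O(|A|\log|A|)$ \cite{BCT}.
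\item[(P2)] Multiplication by a constant of modulus $q^{O(n^2)}$ costs $O(n^2\log q)$, by repeated doubling.
\item[(P3)] If a Fourier transform on $G$ costs $L$, its inverse costs $O(L+|G|)$. By Fourier inversion, the inverse is the transpose up to permutations and the factors $d_\pi/|G|$. The transpose is computed by reversing the program; see \cite[Chapter 13]{BCS}.
\end{itemize}

\subsection{Based spaces}
\begin{definition}
A \textbf{based space} is a finite-dimensional Hilbert space given as an orthogonal sum of one-dimensional subspaces, its \textbf{lines}. A vector is stored by its coordinates with respect to one unit vector in each line. A group acts \textbf{monomially} if it acts unitarily and permutes the lines.
\end{definition}

The basic example is $\C[G]$, with $G\times G$ acting by left and right translation. If $K$ acts monomially on $M$, then the fixed space $M^K$ is a based space, and so is the eigenspace of any linear character of $K$. Its lines are the nonzero orthogonal projections of the lines of $M$, at most one for each $K$-orbit.

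Suppose that $M=\bigoplus_OM_O$, where the $M_O$ are sums of lines and are permuted by $K$. Projection onto one summand from each $K$-orbit gives
\begin{equation}\label{orbit}
M^K\cong\bigoplus_{O\bmod K}M_O^{K_O},
\end{equation}
where $K_O$ is the stabilizer of $M_O$. This map takes lines to lines and is a multiple of an isometry on each summand. We may therefore use the same coordinates on both sides.

If an abelian group $A$ acts monomially on $M$, let $M_A$ be the same Hilbert space with a new system of lines, namely the lines of all the eigenspaces of $A$. The next two lemmas are proved in Appendix \ref{appA}.

\begin{lemma}\label{abelian}
Suppose that a subgroup $A'\le A$, possibly trivial, preserves every line of $M$. Then passing between the coordinates of $M$ and of $M_A$, in either direction, costs $O(1+\log|A/A'|)$ per coordinate.
\end{lemma}

\begin{lemma}\label{equivariant}
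Let $A\rtimes K$ act monomially on $M$, with $A$ abelian. Suppose that a $K$-stable subgroup $A'\le A$ preserves every line of $M$, and that $K$ acts trivially on $A/A'$. Then passing between the coordinates of $M^K$ and of $(M_A)^K$, in either direction, costs $O(1+\log|A/A'|)\dim M^K$.
\end{lemma}

\subsection{Representations of the general linear group}
Write $\F=\F_q$ and $G_n=GL_n(\F)$, with $G_0$ trivial. We embed $G_k$ in the upper left corner of $G_n$. Let $W_k\subseteq\F^n$ be the span of the first $k$ standard column vectors, and let $\varepsilon_k$ be the $k$th coordinate functional. Put
\[
A_k=\{1+v\varepsilon_k: v\in W_{k-1}\},\qquad P_k=G_{k-1}A_k,\qquad N_m=A_{m+1}\cdots A_n .
\]
Then $A_k\cong W_{k-1}$ is abelian, and the \textbf{mirabolic subgroup} $P_k$ is the stabilizer of $\varepsilon_k$ in $G_k$. The group $N_m$ consists of the upper unitriangular matrices that fix $W_m$ pointwise.

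Fix a nontrivial additive character $\psi$ of $\F$. Let $e_m\in\C[N_m]$, for $0\le m\le n$, and $e_k'\in\C[N_k]$, for $1\le k\le n$, be the idempotents of the respective linear characters
\[
u\mapsto\psi\Big(\sum_{m<i<n}u_{i,i+1}\Big),\qquad u\mapsto\psi\Big(\sum_{k\le i<n}u_{i,i+1}\Big).
\]
Then $e_m$ commutes with $G_m$ and $e'_k$ commutes with $P_k$. Also $e_n=e_n'=1$ and $e_1'=e_0$. We write $N_m^n$ and $e_m^n$ when the ambient group must be shown.

By Green's theorem \cite{Green}, \cite[Chapter IV]{Mac}, an element $\pi\in\hat G_n$ is labelled by a family of partitions $\pi_\rho$. Here $\rho$ runs over the cuspidal representations of all the groups $G_d$, we put $\deg\rho=d$, and $\sum_\rho|\pi_\rho|\deg\rho=n$. The \textbf{cuspidal support} $[\pi]$ is the function $\rho\mapsto|\pi_\rho|$. We call $\pi$ \textbf{generic} if every $\pi_\rho$ has at most one row. A generic representation is determined by its cuspidal support, and $G_n$ has $h_n=q^n-q^{n-1}$ of them, with $h_0=1$. Write $\mu\prec\pi$ if for every $\rho$ the parts interlace:
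\[
(\pi_\rho)_1\ge(\mu_\rho)_1\ge(\pi_\rho)_2\ge(\mu_\rho)_2\ge\cdots .
\]

\begin{theorem}[{see \cite[Chapter III and \S13]{Zel}}]\label{branching}
Let $\pi\in\hat G_n$.
\begin{itemize}
\item[(i)] Let $R$ be the unipotent radical of a parabolic subgroup with Levi factor $G_m\times G_{n-m}$. If $\mu\otimes\nu$ is a constituent of $V_\pi^R$, then $[\pi]=[\mu]+[\nu]$.
\item[(ii)] For $0\le m\le n$, the $G_m$-module $e_mV_\pi$ is the sum of those $\mu\in\hat G_m$ with $\mu\prec\pi$, each occurring once.
\end{itemize}
\end{theorem}

Part (ii) is Pieri's rule combined with its case $m=0$, which says that the Gel'fand--Graev representation is the multiplicity-free sum of the generic representations.

\section{The Mirabolic Approach}\label{approach}

The algorithm has four steps.
\begin{itemize}
\item[I.] Use abelian transforms to split $f$ into pieces lying in the spaces $e_m\C[G_n]e_{m'}$ with $m,m'<n$.
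\item[II.] Rewrite each of these spaces in terms of $G_m$, $G_{m'}$ and Gel'fand--Graev Hecke algebras.
\item[III.] Transform the Hecke algebras directly, and the other factors recursively.
\item[IV.] Recover the Fourier coefficients as short linear combinations.
\end{itemize}
The share of the data that belongs to $(m,m')$ decays geometrically in $m+m'$. For this reason the recursion will affect only the constant.

\subsection{The choice of representations}
Let $2\le k\le n$. For $\ell\in W_{k-1}^*$, let $E_\ell\in\C[A_k]$ be the idempotent of the character $1+v\varepsilon_k\mapsto\psi(\ell(v))$. Then
\[
E_0e_k'=e_{k-1},\qquad E_{\varepsilon_{k-1}}e_k'=e'_{k-1},\qquad yE_\ell y^{-1}=E_{\ell y^{-1}}\quad(y\in G_{k-1}).
\]
Choose a transversal $Y_i$ of $G_i/P_i$ for each $i\ge1$, so that $|Y_i|=q^i-1$. Since $G_{k-1}$ is transitive on the nonzero $\ell$, we have a decomposition into orthogonal self-adjoint idempotents
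\begin{equation}\label{step}
e_k'=e_{k-1}+\sum_{y\in Y_{k-1}}y\,e'_{k-1}\,y^{-1}.
\end{equation}
Put $X_m=Y_{n-1}\cdots Y_{m+1}$, with $X_{n-1}=\{1\}$. Iterating \eqref{step} gives
\[
1=\sum_{m<n}\sum_{x\in X_m}xe_mx^{-1}.
\]

We now define orthonormal bases of the unitary modules $V_\pi$ by induction on $n$. For $m<n$ and $\mu\in\hat G_m$ with $\mu\prec\pi$, fix an isometric $G_m$-embedding $\iota_{\pi\mu}:V_\mu\to e_mV_\pi$. The basis of $V_\pi$ consists of the vectors
\begin{equation}\label{basis}
\pi(x)\,\iota_{\pi\mu}v\qquad(m<n,\ x\in X_m,\ \mu\prec\pi,\ v\text{ a basis vector of }V_\mu).
\end{equation}
From now on $\hat G_n$ refers to these matrix representations. We also set $\iota_{\pi\pi}=1$.

\begin{definition}
For $0\le m,m'\le n$, the based space $\cB^n_{m,m'}=e_m\C[G_n]e_{m'}$ is called a \textbf{corner}. The \textbf{transform} of $f\in\cB^n_{m,m'}$ is the family of matrices
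\[
\hat f(\pi;\mu,\mu')=\iota_{\pi\mu}^*\,\pi(f)\,\iota_{\pi\mu'}\qquad(\pi\in\hat G_n,\ \mu\in\hat G_m,\ \mu'\in\hat G_{m'},\ \mu,\mu'\prec\pi).
\]
Its cost is $L(n;m,m')$, and its cost per coordinate is $t(n;m,m')$.
\end{definition}

By Wedderburn's theorem and Theorem \ref{branching}(ii), the transform is an isomorphism of $(G_m,G_{m'})$-bimodules onto $\bigoplus_{\pi,\mu,\mu'}\Hom(V_{\mu'},V_\mu)$. For $m=m'=n$ it is the Fourier transform on $G_n$.

The lines of a corner are spanned by the nonzero elements $e_mge_{m'}$, which have norm $|N_mgN_{m'}|^{-1/2}$. By (P2), changing between such a basis and the orthonormal one costs $O(n^2\log q)$ per coordinate.

\subsection{Reduction to corners}
\begin{lemma}\label{split}
For $n\ge1$ and $0\le m'\le n$,
\[
L(n;n,m')\le\sum_{m<n}|X_m|\,L(n;m,m')+O(n^2\log q)\dim\cB^n_{n,m'}.
\]
The same holds with the left and right indices interchanged.
\end{lemma}

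\begin{proof}
By \eqref{basis}, the rows of $\pi(f)\iota_{\pi\mu'}$ indexed by $x\in X_m$ and $\mu$ form the $(\pi;\mu,\mu')$ component of the transform of $e_mx^{-1}f$. So it suffices to compute all the elements $e_mx^{-1}f$.

The group $A_k$ acts monomially on $e_k'\C[G_n]e_{m'}$ by left multiplication. For $F$ in this space, Lemma \ref{abelian} computes the components of $F$ under \eqref{step} at a cost of $O(k\log q)$ per coordinate. Left multiplication by $y^{-1}$ takes the lines of the $y$th eigenspace to the lines of $e'_{k-1}\C[G_n]e_{m'}$. Thus we obtain $e_{k-1}F$ and all the elements $e'_{k-1}y^{-1}F$. Start with $F=f$ and do this for $k=n,\dots,2$. The total number of coordinates never changes, so the bound follows. The argument on the right is the same.
\end{proof}

\subsection{Transforming a corner}
The corner $\cB^n_{0,0}$ is the Gel'fand--Graev Hecke algebra. Its transform consists of one number $\hat f(\sigma)=\tr\sigma(f)$ for each generic $\sigma$, and we call it the \textbf{Bessel transform}. The following theorem is proved in Section \ref{bessel}.

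\begin{theorem}\label{besselthm}
For $n\ge1$, $t(n;0,0)=O(n^2\log q)$.
\end{theorem}

Now fix $m,m'<n$. For each $k$ with $0\le k\le\min(m,m')$ and $r:=n-m-m'+k\ge0$, put
\[
\cM_k=\big(\cB^m_{m,k}\otimes_{\C[G_k]}\cB^{m'}_{k,m'}\big)\otimes\cB^r_{0,0}.
\]
Let $I$ and $J$ be transversals of $G_m/G_kN_k^m$ and of $G_kN_k^{m'}\backslash G_{m'}$. The first two factors are free $\C[G_k]$-modules of ranks $|I|$ and $|J|$. Hence $\cM_k$ has the \textbf{standard basis}
\[
ige_k^m\otimes e_k^{m'}j\otimes e_0^rhe_0^r\qquad(i\in I,\ g\in G_k,\ j\in J),
\]
with one $h\in G_r$ for each line of $\cB^r_{0,0}$. For $u=\xi\otimes\eta\otimes\zeta\in\cM_k$ define
\[
\hat u(\kappa,\sigma;\mu,\mu')=\hat\zeta(\sigma)\,\mu(\xi)\,\iota_{\mu\kappa}\,\iota_{\mu'\kappa}^*\,\mu'(\eta),
\]
where $\mu\in\hat G_m$, $\mu'\in\hat G_{m'}$, $\kappa\in\hat G_k$ satisfies $\kappa\prec\mu,\mu'$, and $\sigma\in\hat G_r$ is generic. This is the tensor product of the transforms of the three corners. It is therefore a bimodule isomorphism from $\cM_k$ onto $\bigoplus_{\kappa,\sigma,\mu,\mu'}\Hom(V_{\mu'},V_\mu)$.

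Steps II and IV rest on the next proposition, proved in Section \ref{corners}.

\begin{proposition}\label{mackey}
There is a bimodule isomorphism $\Psi:\bigoplus_k\cM_k\to\cB^n_{m,m'}$ with the following properties.
\begin{itemize}
\item[(i)] It takes each standard basis vector to an element $e_mge_{m'}$ with $g\in G_n$.
\item[(ii)] Each matrix $\widehat{\Psi u}(\pi;\mu,\mu')$ is a linear combination of at most $2^{\min(m,m')}$ of the matrices $\hat u(\kappa,\sigma;\mu,\mu')$. The coefficients are independent of $u$ and have modulus at most $1$.
\end{itemize}
\end{proposition}

Step III is carried out as follows.

\begin{lemma}\label{tensor}
On $\cM_k$, the cost per coordinate of $u\mapsto\hat u$ is
\[
O\big(t(m;m,k)+t(k;k,k)+t(m';k,m')+n^2\log q\big).
\]
\end{lemma}

\begin{proof}
Apply Theorem \ref{besselthm} along the last factor. For each $\sigma$ we are left with an element $\sum_{j\in J}\xi_j\otimes e_k^{m'}j$, and we need the matrices
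\begin{equation}\label{want}
\sum_j\big(\mu(\xi_j)\iota_{\mu\kappa}\big)\big(\iota^*_{\mu'\kappa}\mu'(j)\big).
\end{equation}
First transform each $\xi_j$. For fixed $j$ and $\kappa$, stack the matrices $\mu(\xi_j)\iota_{\mu\kappa}$ vertically, over all $\mu\succ\kappa$. The stack has $d_\kappa$ columns. It has $\sum_{\mu\succ\kappa}d_\mu=|I|d_\kappa$ rows, because $\cB^m_{m,k}$ is free of rank $|I|$ over $\C[G_k]$. Cut it into square matrices $Z_{ij}(\kappa)$, indexed by $i\in I$.

Next use $|I||J|$ inverse transforms on $G_k$ to find $z_{ij}\in\C[G_k]$ with $\kappa(z_{ij})=Z_{ij}(\kappa)$ for every $\kappa$. Finally transform the $|I|$ elements $\eta_i=\sum_jz_{ij}e_k^{m'}j$ of $\cB^{m'}_{k,m'}$. This yields
\[
\iota^*_{\mu'\kappa}\mu'(\eta_i)=\sum_jZ_{ij}(\kappa)\,\iota^*_{\mu'\kappa}\mu'(j).
\]
The stack of these matrices over $i$ is the stack of the matrices \eqref{want} over $\mu$. Each of the three stages acts on $|I||J||G_k|$ coordinates, so the bound follows from (P2) and (P3).
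\end{proof}

\section{The Complexity of Fourier Transforms on the Linear Groups}\label{complexity}

Apart from the trivial groups, which need no operations, both families have $\log|G|\asymp n^2\log q$.

\subsection{The General Linear Group}
\begin{theorem}[cf.\ Theorem \ref{GL}]
For $n\ge1$, the Fourier transform on $G_n$ in the bases \eqref{basis} costs $O(n^2\log q)\,|G_n|$.
\end{theorem}

\begin{proof}
Let $\Pi_n=\prod_{i=1}^n(q^i-1)$, so that $\frac14q^{\binom{n+1}2}<\Pi_n\le q^{\binom{n+1}2}$. We have
\[
|G_n|=q^{\binom n2}\Pi_n,\qquad|X_m|=\Pi_{n-1}/\Pi_m,\qquad\dim\cB^n_{n,m}=\dim\cB^n_{m,n}=q^{\binom m2}\Pi_n.
\]
Consequently
\begin{align}
|X_m|\dim\cB^n_{n,m}&\asymp q^{-m}|G_n|,\label{w1}\\
|X_m||X_{m'}|\dim\cM_k=\Pi_{n-1}^2\,q^{\binom k2}h_r/\Pi_k&\asymp q^{-m-m'}|G_n|.\label{w2}
\end{align}
Define
\[
s_n=n^2\log q+\frac1{|G_n|}\sum_{m,m'<n}|X_m||X_{m'}|\,L(n;m,m'),
\]
so $s_0=0$. Lemma \ref{split}, applied on both sides, gives $t(n;n,n)=O(s_n)$. Applied on one side and combined with \eqref{w1}, it shows that $t(n;n,k)$ and $t(n;k,n)$ are $O(q^ks_n)$ for all $k\le n$. It remains to bound $s_n$.

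To transform $\cB^n_{m,m'}$ we apply $\Psi^{-1}$, then Lemma \ref{tensor}, then Proposition \ref{mackey}(ii). By Proposition \ref{mackey}(i), the first of these only permutes and rescales the coordinates. By \eqref{w2}, the quantity $|X_m||X_{m'}|L(n;m,m')/|G_n|$ is therefore at most a constant times
\begin{equation}\label{corner}
q^{-m-m'}\sum_{k\le\min(m,m')}\big(q^ks_m+s_k+q^ks_{m'}+n^2\log q+2^{\min(m,m')}\big).
\end{equation}
We sum this over $m,m'<n$. Since $\sum_{m'\ge k}q^{k-m'}\le2$, the first and third terms each contribute at most $2\sum_{m<n}(m+1)q^{-m}s_m$. The second contributes at most $4\sum_{k<n}q^{-2k}s_k$. The last two contribute $O(n^2\log q)$, because $q^{-m-m'}2^{\min(m,m')}\le2^{-\max(m,m')}$.

Hence the numbers $\tilde s_n=s_n/(n^2\log q)$ satisfy
\[
\tilde s_n\le c_0\Big(1+\sum_{1\le m<n}(m+1)2^{-m}\tilde s_m\Big)
\]
for an absolute constant $c_0$. By induction, $\tilde s_n\le c_0\prod_{1\le m<n}(1+c_0(m+1)2^{-m})$. This product is bounded independently of $n$ and $q$.
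\end{proof}

\subsection{The Special Linear Group}
Regarding a function on $SL_n(\F)$ as a function on $G_n$ would waste a factor $q-1$. We avoid this by transforming $q-1$ of its pieces at once.

\begin{theorem}[cf.\ Theorem \ref{SL}]
For $n\ge2$, the group $H=SL_n(\F)$ has a Fourier transform of cost $O(n^2\log q)\,|H|$.
\end{theorem}

\begin{proof}
Choose each $Y_i$ so that the determinant is equidistributed on it. This is automatic for $i=1$. For $i\ge2$ it is possible because $\det P_i=\F^\times$ and $q-1$ divides $|Y_i|$.

Let $\Xi$ be the cyclic group of characters of $\F^\times$, viewed as characters of each $G_m$ through the determinant. Let $\chi\in\Xi$, and let $Q$ be a unitary intertwiner from $\pi\otimes\chi$ to the equivalent member $\pi'$ of $\hat G_n$. Then $Q$ commutes with each $e_m$. By Theorem \ref{branching}(ii), it maps the image of $\iota_{\pi\mu}$ onto the image of $\iota_{\pi',\mu\otimes\chi}$. It also commutes with each $x\in X_m$ up to a scalar. By induction on $n$, $Q$ is a monomial matrix in the bases \eqref{basis}. It follows that pointwise multiplication $f\mapsto\chi f$ is a monomial action of $\Xi$ on the transformed coordinates of every corner.

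Let $f\in\C[H]$, and compute the pieces $e_mx^{-1}fx'e_{m'}$ as in Lemma \ref{split}. Since $A_k\le H$, every intermediate piece is supported on a single coset of $H$. Each stage is invertible, so it has exactly $|H|$ coordinates on these cosets. The cost is $O(n^2\log q)|H|$.

The piece indexed by $(x,x')$ is supported on the matrices of determinant $\det(x^{-1}x')$. Unless $m=m'=n-1$, the pieces in $\cB^n_{m,m'}$ thus fall into $|X_m||X_{m'}|/(q-1)$ batches, each containing one piece of every determinant. Transform the sum of each batch. The summands are eigenvectors of $\Xi$ for distinct characters. Lemma \ref{abelian} therefore separates their transforms, at a cost of $O(\log q)\dim\cB^n_{m,m'}$ per batch. The total is $O(s_n|G_n|/(q-1))$. For $m=m'=n-1$ there is a single piece, and by \eqref{corner} its transform costs $O(q^{1-n}n^2\log q)|G_n|$. Both totals are $O(n^2\log q)|H|$.

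Each entry of each $\pi(f)$ is now one computed number times a constant of modulus at most $1$. We form $\pi(f)$ only for one $\pi$ in each $\Xi$-orbit on $\hat G_n$. Comparing central characters shows that the stabilizer $\Xi_\pi$ has order at most $n$. Since $\sum_\pi d_\pi^2/|\Xi_\pi|=|H|$ over these representatives, there are at most $n|H|$ entries.

Let $Q$ be the intertwiner for a generator of $\Xi_\pi$, scaled so that $Q^{|\Xi_\pi|}=1$. By Clifford theory its powers span $\operatorname{End}_H(V_\pi)$, and its eigenspaces, as $\pi$ varies over the representatives, give each irreducible representation of $H$ exactly once. As $Q$ is monomial, we may apply Lemma \ref{abelian} to the rows and columns of $\pi(f)$. This gives the Fourier transform on $H$ at a further cost of $O(n\log q)|H|$.
\end{proof}

\subsection{Unrestricted Constants}
\begin{proof}[Proof of Theorem \ref{unres}]
A program for a linear map over $\C$ can be made linear at the price of a constant factor \cite[Chapter 13]{BCS}. So we may repeat the analysis with arbitrary constants. The factor $\log q$ enters all our estimates only through (P1) and (P2), and (P2) now costs one step.

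Every abelian group to which we apply (P1) is an elementary abelian $p$-group or is cyclic. Put $\lambda=\log q/(\log p)^\delta\ge1$. If such a group has order at most $q^d$, its transform costs $O(d\lambda)$ per coordinate; in the elementary abelian case we transform one cyclic factor at a time. All the estimates therefore hold with $\lambda$ in place of $\log q$.
\end{proof}

\section{The Structure of the Corners}\label{corners}

In this section we prove Proposition \ref{mackey}, which is an explicit form of Mackey's formula. Put $a=m-k$ and $a'=m'-k$. For $h\in G_r$ let
\[
w(h)=\begin{pmatrix}1_k&0&0&0\\0&0&0&1_a\\0&0&h&0\\0&1_{a'}&0&0\end{pmatrix},
\]
with row blocks of sizes $k,a,r,a'$ and column blocks of sizes $k,a',r,a$. Extend $w$ linearly to $\C[G_r]$, and define
\[
\Psi(\xi\otimes\eta\otimes\zeta)=\xi\,e_m\,w(\zeta)\,e_{m'}\,\eta .
\]
This is a well-defined bimodule map, because $G_k$ commutes with $e_m$, $w(h)$ and $e_{m'}$.

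\subsection{The map $\Psi$ is an isomorphism}
Block multiplication gives the following inclusions:
\begin{gather*}
w(h)^{-1}uw(h)\in N^n_{m'}\quad(u\in N_k^m),\qquad w(h)uw(h)^{-1}\in N^n_m\quad(u\in N_k^{m'}),\\
w(uh)w(h)^{-1}\in N^n_m,\qquad w(h)^{-1}w(hu)\in N^n_{m'}\qquad(u\in N_0^r).
\end{gather*}
In each case the new element has the same character value as $u$. Therefore
\begin{equation}\label{psi}
\Psi(xe_k^m\otimes e_k^{m'}y\otimes e_0^rhe_0^r)=e_m\,xw(h)y\,e_{m'}\qquad(x\in G_m,\ y\in G_{m'}),
\end{equation}
which is property (i).

By the Bruhat decomposition, the bimodule $\cB^n_{m,m'}$ is generated by the elements $e_mge_{m'}$ with $g$ a monomial matrix. Suppose that $e_mge_{m'}\ne0$, and let $j(i)$ be the column of the nonzero entry in row $i$. We cannot have $m<i<n$ and $j(i)\le m'<j(i+1)$. For then $g^{-1}$ would conjugate the root subgroup $(i,i+1)$ of $N_m$, where the character is nontrivial, to a root subgroup of $N_{m'}$ where it is trivial.

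So the rows $i>m$ with $j(i)\le m'$ form a final segment of the rows. By symmetry, the columns beyond $m'$ whose nonzero entry lies in the first $m$ rows form a final segment of the columns. Let $k$ be the number of nonzero entries in the upper left $m\times m'$ block. Multiplying by monomial matrices from $G_m$ on the left and from $G_{m'}$ on the right now brings $g$ to the form $w(h)$. By \eqref{psi}, $\Psi$ is surjective.

To compare dimensions, it suffices to match the labels $\pi$ with the labels $(\kappa,\sigma)$ for fixed $\mu,\mu'$. We use the local rule of the Robinson--Schensted--Knuth correspondence \cite{Fomin}, for one $\rho$ at a time, and omit $\rho$ from the notation. Put $\alpha_i=\max(\mu_i,\mu_i')$ and $\beta_i=\min(\mu_i,\mu_i')$. The interlacing conditions say that $\pi_1\ge\alpha_1$, and that $\pi_{i+1}$ and $\kappa_i$ both lie in $[\alpha_{i+1},\beta_i]$. Thus
\[
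\sigma_1=\pi_1-\alpha_1,\qquad\kappa_i=\alpha_{i+1}+\beta_i-\pi_{i+1}
\]
is a bijection, and $|\pi|+|\kappa|=|\mu|+|\mu'|+|\sigma|$. Summing over $\rho$ with weights $\deg\rho$ gives $n+k=m+m'+r$, as required. Hence $\Psi$ is an isomorphism.

\subsection{Sparsity}
By Schur's lemma, $\widehat{\Psi u}(\pi;\mu,\mu')$ is a fixed linear combination of the matrices $\hat u(\kappa,\sigma;\mu,\mu')$. Each coefficient is an entry of some $\pi(\Psi(\xi\otimes\eta\otimes\zeta))$ in which the transforms of $\xi,\eta,\zeta$ each have a single nonzero entry, equal to $1$. Such elements have operator norm at most $1$ in every unitary representation. So the coefficients have modulus at most $1$.

To see which coefficients vanish, choose distinct primes $\phi_\rho$ and put $\phi(\pi)=\prod_\rho\phi_\rho^{|\pi_\rho|}$. Let $z_j$ be the central element of $\C[G_j]$ that acts on each $V_\pi$ by $\phi(\pi)$. By Theorem \ref{branching}(i), $z_{i+j}$ acts as $z_i\otimes z_j$ on any vector fixed by the unipotent radical of a parabolic subgroup with Levi factor $G_i\times G_j$. We use this three times.

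First, $z_ne_m=(z_m\otimes z_{n-m})e_m$, and $1\otimes z_{n-m}$ commutes with $\xi$ and with $e_m$.

Second, consider the unipotent matrices that differ from the identity only in block $(4,3)$, for the block sizes $k,a,r,a'$. They fix $w(h)e_{m'}$ on the left, since $w(h)^{-1}$ conjugates them into the kernel of the character of $N_{m'}$. Hence
\[
(1\otimes z_{n-m})\,w(\zeta)\,e_{m'}=w(z_r\zeta)\,e_{m'}\,(1\otimes z_{a'}),
\]
where the last factor lies in $\C[G_k\times G_{a'}]\subseteq\C[G_{m'}]$.

Third, $\eta=e_k^{m'}\eta$ gives $(1\otimes z_{a'})\eta=z_k^{-1}z_{m'}\eta$. Altogether,
\[
z_n\Psi(\xi\otimes\eta\otimes\zeta)=\Psi(z_m\xi\otimes z_k^{-1}z_{m'}\eta\otimes z_r\zeta).
\]
A coefficient can therefore be nonzero only if $\phi(\pi)\phi(\kappa)=\phi(\mu)\phi(\mu')\phi(\sigma)$, that is, only if
\[
[\pi]+[\kappa]=[\mu]+[\mu']+[\sigma].
\]
Given $\pi,\mu,\mu'$, the generic representation $\sigma$ is then determined by $\kappa$. In turn $\kappa$ is determined by a subset of the at most $m$ boxes of $\mu$, and likewise for $\mu'$. So there are at most $2^{\min(m,m')}$ nonzero coefficients. This proves (ii). \qed

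\section{The Bessel Transform}\label{bessel}

Fix $n\ge1$ and write $G=G_n$. Since $\hat f(\sigma)=\tr\sigma(f)$, it suffices to average $f$ under conjugation and multiply by the character table. We must do this without ever expanding $f$ into its $|G|$ coefficients.

\subsection{Averaging in stages}
For $1\le k\le n$, let $\cD_k$ be the based space of elements of $e_k'\C[G]e_k'$ that commute with $P_k$. Each line is supported on a set
\[
\bigcup_{y\in P_k}yN_kgN_ky^{-1},
\]
which we call a \textbf{$k$-cell}, and distinct lines have distinct cells. Note that $\cD_1=\cB^n_{0,0}$. For $2\le k\le n$ and $f\in\cD_{k-1}$, put
\[
\beta_k(f)=|Y_{k-1}|^{-1/2}\sum_{y\in Y_{k-1}}yfy^{-1}.
\]
The term of $y$ lies in $E_\ell e_k'\C[G]e_k'E_\ell$ with $\ell=\varepsilon_{k-1}y^{-1}$. So the terms are orthogonal and commute with $A_k$, while their sum commutes with $G_{k-1}$. Thus $\beta_k:\cD_{k-1}\to\cD_k$ is an isometry, and it multiplies all traces by $|Y_{k-1}|^{1/2}$.

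Working in the whole of $\cD_k$ would lose a factor of order $n$. We first locate the cells that can actually be reached from $\cD_1$.

\subsection{Good cells}
Let $T_k(g)$ be the largest $g$-stable subspace of $W_k$, regarded as an $\F[t]$-module with $t$ acting as $g$. As $N_k$ fixes $W_k$ pointwise, this module depends only on $N_kgN_k$. For $y\in G_k$ we have $T_k(ygy^{-1})=yT_k(g)$.

\begin{definition}
A linear functional on a finite $\F[t]$-module is \textbf{good} if it is nonzero on every nonzero primary component. An element $g$, or its $k$-cell, is \textbf{$k$-good} if $\varepsilon_k$ is good on $T_k(g)$. Let $\cD_k^\circ$ be the sum of the lines of $\cD_k$ whose cells are $k$-good. For a line $\gamma$ of $\cD_k$, let $c_\gamma$ be the characteristic polynomial of $g$ on $T_k(g)$, for any $g$ in its cell.
\end{definition}

Every $1$-cell is $1$-good, so $\cD_1^\circ=\cD_1$. For a subspace $T\subseteq\F^n$, let $R_T$ be the abelian group $\{1+b:b\in\Hom(\F^n/T,T)\}$.

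\begin{lemma}\label{splitting}
Let $T$ be a sum of primary components of $T_k(g)$. Then every element of $R_Tg$ has the form $u\,xgx^{-1}$ with $x\in R_T$ and $u\in R_T\cap N_k$.
\end{lemma}

\begin{proof}
For $x=1+b$ and $u=1+b'$ in $R_T$, we have $u\,xgx^{-1}=(1+b'+b-gbg^{-1})g$. Also $u\in N_k$ whenever $b'$ vanishes on $W_k$. We must show that the resulting elements $b'+b-gbg^{-1}$ fill $\Hom(\F^n/T,T)$.

Let $\alpha\in\Hom(T,\F^n/T)$ annihilate them all under the trace pairing. Then $\alpha$ commutes with $g$ and has image in $W_k/T$. This image is $g$-stable, so it lies in $T_k(g)/T$. The modules $T$ and $T_k(g)/T$ have coprime characteristic polynomials. Hence $\alpha=0$.
\end{proof}

\begin{lemma}\label{support}
We have $\beta_k(\cD_{k-1}^\circ)\subseteq\cD_k^\circ$. Moreover, let $\gamma$ be a line of $\cD_{k-1}^\circ$ whose image has a nonzero coordinate on a line $\gamma'$. Then every irreducible factor of $c_\gamma$ occurs in $c_{\gamma'}$ with strictly larger multiplicity.
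\end{lemma}

\begin{proof}
Let $F=\beta_k(f)$ with $f\in\cD^\circ_{k-1}$. Then $E_0F=0$, and for $\ell\ne0$ the function $E_\ell F$ is supported on those $g$ for which $\ell$ is good on $T_{k-1}(g)$.

Suppose that $g$ is not $k$-good. Then some primary component $T\ne0$ of $T_k(g)$ lies in $W_{k-1}$, and so $T$ is also a primary component of $T_{k-1}(g)$. The elements of $R_T$ agree with the identity in rows $k,\dots,n$. Hence $R_T\subseteq P_kN_k$ commutes with $F$, and the character defining $e_k'$ is trivial on $R_T\cap N_k$. By Lemma \ref{splitting}, $F$ is constant on $R_Tg$. Therefore
\[
F(g)=\frac1{|T|}\sum_{v\in T}F\big((1+v\varepsilon_k)g\big)=\sum_{\ell|_T=0}(E_\ell F)(g)=0 .
\]

For the second claim, take $g$ in the cell of $\gamma'$. It is $G_{k-1}$-conjugate to an element of the cell of $\gamma$, so $T_{k-1}(g)$ has characteristic polynomial $c_\gamma$. The functional $\varepsilon_k$ vanishes on $T_{k-1}(g)$ and is good on $T_k(g)$. So each nonzero primary component of $T_{k-1}(g)$ is properly contained in one of $T_k(g)$.
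\end{proof}

\subsection{Counting good cells}
Put $B(s)=(s+1)^{\sqrt{2s}}$, which is increasing and has $B(0)=1$. For a monic polynomial $c=\prod_xx^{s_x}$, factored into irreducibles, put $\nu(c)=\prod_xB(s_x)$.

\begin{lemma}\label{orbits}
If the $\F[t]$-module $T$ has characteristic polynomial $c$, then $\Aut(T)$ has at most $\nu(c)$ orbits on $T^*$.
\end{lemma}

\begin{proof}
By Burnside's lemma there are as many orbits on $T^*$ as on $T$. We may assume that $c=x^s$ and $T=\bigoplus_i(\F[t]/x^i)^{n_i}$. At most $\sqrt{2s}$ of the $n_i$ are nonzero. On each nonzero summand the group $GL_{n_i}(\F[t]/x^i)$ has $i+1\le s+1$ orbits.
\end{proof}

\begin{lemma}\label{count}
For $1\le k\le n$ we have $\dim\cD_k^\circ=O(q^n)$. For $k<n$ we also have $\sum_\gamma\nu(c_\gamma)=O(q^n)$, the sum being over the lines of $\cD_k^\circ$.
\end{lemma}

\begin{proof}
For $c=\prod_xx^{s_x}$ with all $s_x\ge1$, put $\nu^-(c)=\prod_xB(s_x-1)\ge1$. Let $k<n$. The map $\beta_n\cdots\beta_{k+1}:\cD_k^\circ\to\cD_n^\circ$ is injective, so its matrix has a nonzero maximal minor. A nonzero term of that minor gives an injection $\gamma\mapsto\gamma'$ from the lines of $\cD_k^\circ$ to those of $\cD_n^\circ$, along nonzero matrix entries. By Lemma \ref{support}, $\nu(c_\gamma)\le\nu^-(c_{\gamma'})$. Both claims thus follow once we show that the sum of $\nu^-(c_{\gamma'})$ over the lines of $\cD_n^\circ$ is $O(q^n)$.

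An $n$-cell is a $P_n$-conjugacy class. So the $n$-good cells correspond to isomorphism classes of $n$-dimensional modules, with $t$ invertible, equipped with a good functional. A primary component with $s_x=1$ admits just one such structure. One with $s_x=s\ge2$ admits at most $\wp(s)B(s)$, where $\wp$ is the partition function.

Put $a_s=\wp(s)B(s)^2$. This grows subexponentially, so $\sum_{s\ge2}a_sz^s\le c_1z^2$ for $0\le z\le\frac12$, with $c_1$ absolute. If the repeated factors of a characteristic polynomial are fixed and have total degree $j$, there are at most $q^{n-j}$ choices for the remaining factor. Our sum is therefore at most
\[
q^n\prod_x\Big(1+\sum_{s\ge2}a_sq^{-s\deg x}\Big)\le q^n\exp\Big(c_1\sum_{d\ge1}q^d\cdot q^{-2d}\Big)=O(q^n).\qedhere
\]
\end{proof}

\subsection{The cost of one stage}
\begin{lemma}\label{stage}
The map $\beta_k:\cD_{k-1}^\circ\to\cD_k^\circ$ costs $O(kq^n\log q)$.
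\end{lemma}

\begin{proof}
Let $M$ be the based space of elements of $e_k'\C[G]e_k'$ that commute with $A_k$. Its lines are supported on sets
\[
\Omega(g)=\bigcup_{y\in A_k}yN_kgN_ky^{-1}.
\]
Identify $A=A_k$ with $W=W_{k-1}$. Let $A$ act on $M$ by left multiplication and let $K=G_{k-1}$ act by conjugation. This is a monomial action of $A\rtimes K$, and $M^K=\cD_k$.

The eigenspace of $A$ for $\ell=\varepsilon_{k-1}$ is $e'_{k-1}\C[G]e'_{k-1}$, and its stabilizer in $K$ is $P_{k-1}$. By \eqref{orbit}, $\beta_k$ identifies the lines of $\cD_{k-1}$ with those lines of $(M_A)^K$ that belong to nonzero $\ell$. Our task is thus to pass from the coordinates of $(M_A)^K$ to those of $M^K$.

Decompose $M=\bigoplus_DM_D$ according to the double cosets $D=N_{k-1}gN_{k-1}$. Each $M_D$ is $A$-stable. By \eqref{orbit} we may work in $M_D^S$, where $D$ runs over representatives of the $K$-orbits and $S$ is the stabilizer of $D$ in $K$. Put $T=T_{k-1}(g)$ for $g\in D$. The group $S$ acts on $T$ by module automorphisms. We first undo the Fourier transform in the directions $W/T$, and then in the directions $T$.

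\smallskip
\emph{Step 1: $S$ acts unipotently on $W/T$.}
Let $h\in S$ and write $hgh^{-1}=u_1gu_2$ with $u_1,u_2\in N_{k-1}$. Then $h_1g=gh_2$, where $h_1=u_1^{-1}h$ and $h_2=u_2h$. Both $h_i$ act as $h$ on $W$ and unipotently on $\F^n/W$. By Fitting's lemma,
\[
(h_1-1)^n\F^n=(h-1)^nW=(h_2-1)^n\F^n .
\]
The relation $h_1g=gh_2$ now shows that this subspace of $W$ is $g$-stable. It therefore lies in $T$, as claimed.

\smallskip
\emph{Step 2: the directions $W/T$.}
By Step 1, $S$ acts on $W/T$ through a $p$-group, where $p$ is the characteristic. So there is an $S$-stable flag $T=U_0\subset\dots\subset U_j=W$ with $j<k$, whose quotients have order $q$ and trivial $S$-action.

Let $M'\subseteq(M_D)_T$ be the sum of the $T$-eigenspaces for the good functionals on $T$. The group $A\rtimes S$ acts monomially on $M'$, and our input lies in $(M'_A)^S$. Apply Lemma \ref{equivariant} to $M'_{U_{i-1}}$ and the groups $U_{i-1}\le U_i$, for $i=j,\dots,1$. This gives the coordinates in $(M')^S$ at a cost of $O(k\log q)\dim(M')^S$.

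As $D$ varies with $T\ne0$, the lines of $(M'_A)^S$ correspond to distinct lines of $\cD_{k-1}^\circ$. If $T=0$, every element of $D$ is $k$-good, so $(M')^S=M_D^S$ is a summand of $\cD_k^\circ$. By Lemma \ref{count}, the dimensions of the spaces $(M')^S$ add up to $O(q^n)$. Step 2 thus costs $O(kq^n\log q)$.

\smallskip
\emph{Step 3: the directions $T$.}
Assume $T\ne0$. It remains to pass from $(M')^S$ to $M_D^S$. By \eqref{orbit}, this map is block diagonal, with blocks contained in the spaces $M_O^{S_O}$. Here $O$ is a $T$-orbit of lines of $M_D$ and $M_O$ is its span. Each character of $T$ occurs at most once in $M_O$. Hence $\dim M_O^{S_O}$ is at most the number of $S_O$-orbits on $T^*$.

We claim that $S_O$ maps onto $\Aut(T)$. Choose $g$ in the support of a line of $O$, and let $z\in\Aut(T)$. Extend $z$ to $h_0\in K$ by the identity on a complement of $T$ in $W$. Then $h_0gh_0^{-1}$ agrees with $g$ on $T$ and on $\F^n/T$, so it lies in $R_Tg$. By Lemma \ref{splitting} at level $k-1$,
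\[
h_0gh_0^{-1}=u\,xgx^{-1}\qquad\text{with }x\in R_T,\ u\in R_T\cap N_{k-1}.
\]
Write $x^{-1}h_0=yh$ with $y\in N_{k-1}$ and $h\in K$. Then $h|_T=z$. Since $R_T$ is abelian,
\[
hgh^{-1}=(y^{-1}uy)(y^{-1}gy).
\]
The second factor lies in $\Omega(g)$. The first lies in $R_T\cap N_{k-1}$, and hence in $(1+v\varepsilon_k)N_k$ for some $v\in T$. So $hgh^{-1}\in(1+v\varepsilon_k)\Omega(g)$, which means that $h\in S_O$. This proves the claim.

By Lemma \ref{orbits}, each line of $(M')^S$ has at most $\nu(c)$ nonzero coordinates in $M_D^S$, where $c$ is the characteristic polynomial of $T$. The map is an isometry, so its entries have modulus at most $1$, and we apply it entry by entry. As noted in Step 2, $\dim(M')^S$ counts the lines $\gamma$ of $\cD^\circ_{k-1}$ that belong to $D$, and these have $c_\gamma=c$. The total cost of Step 3 is therefore $O(\sum_\gamma\nu(c_\gamma))$, which is $O(q^n)$ by Lemma \ref{count}.
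\end{proof}

\begin{proof}[Proof of Theorem \ref{besselthm}]
By Lemma \ref{stage}, computing $F=\beta_n\cdots\beta_2(f)$ costs $O(n^2q^n\log q)$. Each line of $\cD_n^\circ$ is supported in one conjugacy class. So the orthogonal projection of $F$ onto the class functions, which preserves traces, costs $O(q^n)$. By Lemma \ref{table} in Appendix \ref{appB}, expanding this projection in irreducible characters costs $O(n^2q^n\log q)$. The number $\tr\sigma(f)$ is the coordinate of the contragredient of $\sigma$ times a known constant of size $|G|^{O(1)}$, which we apply by (P2). Finally, $\dim\cB^n_{0,0}=h_n\ge q^n/2$.
\end{proof}

\section{Further Directions}

Theorems \ref{GL} and \ref{SL} determine $L_2(G)$ up to a constant factor. They do not determine $C(G)$, and Theorem \ref{unres} gives no further saving in fixed characteristic. Our bases are adapted to the mirabolic subgroup. We do not know whether the same bound holds in bases adapted to the chain $G_n>G_{n-1}>\cdots$ used in \cite{MRW}.

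We have not improved the bounds of \cite{MRW} for the Weyl groups $B_n$ and $D_n$, or for homogeneous spaces. Most of our decomposition is done by the abelian subgroups $A_k$, for which we know no substitute in the symmetric group. The unitary, symplectic and orthogonal groups do have large abelian unipotent subgroups, but there one needs a replacement for the multiplicity-free rule of Theorem \ref{branching}(ii).

\appendix

\section{Monomial Actions of Abelian Groups}\label{appA}

\begin{proof}[Proof of Lemma \ref{abelian}]
We treat one $A$-orbit of lines at a time. Its stabilizer $A''\supseteq A'$ acts on the span of the orbit by a single character. Extend this character to $A$ and twist the action by the inverse of the extension. The span becomes the regular representation of $A/A''$. Up to phases, the change of coordinates is then the unitary Fourier transform of $A/A''$, and (P1) applies.
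\end{proof}

\begin{proof}[Proof of Lemma \ref{equivariant}]
By \eqref{orbit} we may assume that $A$ is transitive on the lines of $M$. Then each character of $A$ occurs at most once in $M$, and $A'$ acts by a single $K$-invariant character $\chi$.

For $h\in K$, the formula $\theta_h(a)=\chi(h^{-1}aha^{-1})$ defines a character of $A/A'$. The element $h$ sends every extension $\tilde\chi$ of $\chi$ to $\tilde\chi\theta_h$. Hence the $\theta_h$ form a group, and this group is the full annihilator of $A''=\bigcap_h\ker\theta_h\supseteq A'$.

The operators of $A''$ on $M$ commute with those of $K$, so $A''$ acts monomially on $M^K$. Two extensions of $\chi$ lie in the same $K$-orbit exactly when they agree on $A''$. Each such orbit contributes at most one line to $(M_A)^K$. These lines are therefore the nonzero eigenspaces of $A''$ on $M^K$. In other words $(M_A)^K=(M^K)_{A''}$, and Lemma \ref{abelian} applies.
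\end{proof}

\section{Multiplying by the Character Table}\label{appB}

Let $\mathcal A_n$ be the space of class functions on $G_n$, with the inner product for which the irreducible characters are orthonormal. We have $\dim\mathcal A_n\le q^n$ \cite[Lemma 5.9]{MR}. Under parabolic induction, $\mathcal A=\bigoplus_n\mathcal A_n$ is a graded algebra. We use Green's description of it, in the form given in \cite[Chapter IV, \S\S4--6]{Mac}.

\begin{itemize}
\item[(G1)] $\mathcal A$ is isometrically the tensor product of copies $\Lambda_x$ of the ring of symmetric functions, one for each monic irreducible polynomial $x\ne t$, with degrees multiplied by $\deg x$. The class indicators are, up to scalars, the products of Hall--Littlewood functions. The power sums satisfy
\[
\langle p_\lambda(x),p_{\lambda'}(x)\rangle=\delta_{\lambda\lambda'}\,z_\lambda\prod_i\big(q^{\lambda_i\deg x}-1\big)^{-1},
\]
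where $z_\lambda$ is the order of the centralizer of a permutation of type $\lambda$.
\item[(G2)] $\mathcal A$ is likewise the tensor product of copies $\Lambda_\rho$, one for each cuspidal $\rho$. The character of $\pi$ is the product of the Schur functions $s_{\pi_\rho}$.
\item[(G3)] The $\rho$ with $\deg\rho\mid d$ correspond to the Frobenius orbits of characters $\chi$ of $\F_{q^d}^\times$, and
\[
p_{d/\deg\rho}(\rho)=(-1)^{d-1}\sum_{\alpha\in\F_{q^d}^\times}\chi(\alpha)\,p_{d/\deg x_\alpha}(x_\alpha),
\]
where $x_\alpha$ is the minimal polynomial of $\alpha$.
\end{itemize}

\begin{lemma}\label{table}
In $\mathcal A_n$, the change of coordinates from normalized class indicators to irreducible characters costs $O(n^2q^n\log q)$.
\end{lemma}

\begin{proof}
We pass through two further orthonormal bases: the normalized monomials in the $p_i(x)$, and then those in the $p_i(\rho)$.

The first change is made in one factor $\Lambda_x$ at a time. For each $s\ge1$ it applies a unitary matrix of order $\wp(s)$ to at most $q^{n-s\deg x}$ vectors. There are at most $q^d$ polynomials $x$ of degree $d$, so the cost is
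\[
O\Big(\sum_{d\le n}q^d\sum_{s\ge1}\wp(s)^2q^{n-sd}\Big)=O(nq^n).
\]
The last change, from power sums to Schur functions, is bounded in the same way.

For the middle change, let $\mathcal E_d$ be the span of the power sums in (G3), and let $K_d=\dim\mathcal E_d$. Then $\mathcal A$ is the symmetric algebra on $\bigoplus_d\mathcal E_d$. By (G1)--(G3), the change $F_d$ between the two orthonormal bases of $\mathcal E_d$ is, up to sign, the unitary Fourier transform of $\F_{q^d}^\times$ restricted to Frobenius-invariant functions. It costs $O(dq^d\log q)$.

We treat one $d$ at a time. For each $m\le n/d$ we must apply the $m$th symmetric power of $F_d$ to at most $q^{n-dm}$ vectors. To do so, embed $\operatorname{Sym}^m\mathcal E_d$ isometrically in $\mathcal E_d^{\otimes m}$, apply $F_d$ along each of the $m$ axes, and project back. This costs $O(mK_d^{m-1}dq^d\log q)$ per vector. The total is
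\[
O\Big(q^n\log q\sum_{dm\le n}dm\,(K_d/q^d)^{m-1}\Big).
\]
The terms with $d=1$ contribute $O(n^2)$ to the sum. For $d\ge2$ we have $K_d\le q-1+\frac12(q^d-q)\le\frac34q^d$, so the sum over $m$ is $O(d)$. The whole sum is $O(n^2)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Baum} U.~Baum. Existence and efficient construction of fast Fourier transforms on supersolvable groups. \emph{Comput. Complexity}, 1:235--256, 1991.

\bibitem{BC} U.~Baum and M.~Clausen. Some lower and upper complexity bounds for generalized Fourier transforms and their inverses. \emph{SIAM J. Comput.}, 20:451--459, 1991.

\bibitem{BCT} U.~Baum, M.~Clausen, and B.~Tietz. Improved upper complexity bounds for the discrete Fourier transform. \emph{Appl. Algebra Engrg. Comm. Comput.}, 2:35--43, 1991.

\bibitem{BZ} I.~Bernstein and A.~Zelevinsky. Induced representations of reductive $p$-adic groups. I. \emph{Ann. Sci. \'Ecole Norm. Sup. (4)}, 10:441--472, 1977.

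\bibitem{Bru} C.~Bruinsma, P.~M. Posta, J.~Stokvis, D.~Grinko, and M.~Ozols. Quantum Fourier transform toolbox. arXiv:2608.28573.

\bibitem{BCS} P.~B\"urgisser, M.~Clausen, and M.~Shokrollahi. \emph{Algebraic Complexity Theory}. Springer, Berlin, 1997.

\bibitem{CT} J.~Cooley and J.~Tukey. An algorithm for the machine calculation of complex Fourier series. \emph{Math. Comp.}, 19:297--301, 1965.

\bibitem{Fomin} S.~Fomin. Schur operators and Knuth correspondences. \emph{J. Combin. Theory Ser. A}, 72:277--292, 1995.

\bibitem{Green} J.~A. Green. The characters of the finite general linear groups. \emph{Trans. Amer. Math. Soc.}, 80:402--447, 1955.

\bibitem{HU} C.~C.-Y. Hsu and C.~Umans. A new algorithm for fast generalized DFTs. arXiv:1707.00349.

\bibitem{LR} J.~Lafferty and D.~Rockmore. Fast Fourier analysis for $SL_2$ over a finite field and related numerical experiments. \emph{Experiment. Math.}, 1:115--139, 1992.

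\bibitem{Lau} G.~Laumon. Correspondance de Langlands g\'eom\'etrique pour les corps de fonctions. \emph{Duke Math. J.}, 54:309--359, 1987.

\bibitem{Mac} I.~G. Macdonald. \emph{Symmetric Functions and Hall Polynomials}. Oxford University Press, second edition, 1995.

\bibitem{Maslen} D.~Maslen. The efficient computation of Fourier transforms on the symmetric group. \emph{Math. Comp.}, 67:1121--1147, 1998.

\bibitem{MR} D.~Maslen and D.~Rockmore. Separation of variables and the computation of Fourier transforms on finite groups. I. \emph{J. Amer. Math. Soc.}, 10:169--214, 1997.

\bibitem{MRdouble} D.~Maslen and D.~Rockmore. Double coset decompositions and computational harmonic analysis on groups. \emph{J. Fourier Anal. Appl.}, 6:349--388, 2000.

\bibitem{MRW} D.~Maslen, D.~Rockmore, and S.~Wolff. Separation of variables and the computation of Fourier transforms on finite groups, II. arXiv:1512.02445.

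\bibitem{OAIdft} OpenAI. An explicit power saving for the exact discrete Fourier transform. Preprint, \texttt{github.com/openai/math}, September 2026.

\bibitem{OAIomega} OpenAI. An upper bound of $9/4$ for the matrix multiplication exponent. Preprint, \texttt{github.com/openai/math}, October 2026.

\bibitem{SL2} Quasi-linear Fourier transforms for solvable groups and for $SL_2(\F_q)$. Preprint, arXiv:2612.42441.

\bibitem{Sha} J.~Shalika. The multiplicity one theorem for $GL_n$. \emph{Ann. of Math. (2)}, 100:171--193, 1974.

\bibitem{Umans} C.~Umans. Fast generalized DFTs for all finite groups. arXiv:1901.02536.

\bibitem{YL} Z.~Yao and S.~Liu. A numerical refinement of an exact discrete Fourier transform bound. arXiv:2611.01257.

\bibitem{Zel} A.~Zelevinsky. \emph{Representations of Finite Classical Groups: A Hopf Algebra Approach}, volume 869 of \emph{Lecture Notes in Mathematics}. Springer, Berlin, 1981.

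\end{thebibliography}

\end{document}
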